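\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{lem}{Lemma}[section]
\newtheorem{claim}{Claim}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem*{main}{Main Theorem}
\newtheorem*{crit}{Curvature Criterion}
\newtheorem*{cut}{Cut-off Lemma}
\newtheorem*{ques}{Question}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ddb}{i\partial\bar\partial}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\title{COMPLETE K\"AHLER METRICS OF\\ NEGATIVE HOLOMORPHIC SECTIONAL CURVATURE\\ ON COMPLEMENTS OF PLANE QUINTICS\\ AND OF SMOOTH HYPERSURFACES}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct smooth plane curves of every degree $d\geq5$ whose complements carry complete K\"ahler metrics of holomorphic sectional curvature at most $-1$. The bound on the degree is optimal. In $\PP^n(\CC)$, for any $n\geq2$, we construct smooth hypersurfaces with the same property in every large degree.
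\end{abstract}

\section{Introduction and the main result}

The logarithmic Kobayashi conjecture predicts that the complement of a generic hypersurface $D\subset\PP^n=\PP^n(\CC)$ of degree $d\geq2n+1$ is hyperbolic. Zaidenberg \cite{Z} found smooth plane curves with hyperbolic complement in every degree $d\geq5$. Brotbek and Deng \cite{BD} proved the conjecture in large degree, and Guo, Hou and Xie \cite{GHX} have recently reached the bound $2n+1$ for almost every $D$ when $n$ is large. None of these proofs gives a negatively curved Hermitian metric.

Such metrics are the classical source of hyperbolicity: by Ahlfors' lemma, a Hermitian manifold of holomorphic sectional curvature at most $-1$ is hyperbolic \cite{K}. The converse is false, as Demailly showed \cite[\S8]{De}. There is thus a stronger, metric problem: \emph{can the complement of a smooth hypersurface in $\PP^n$, $n\geq2$, carry a complete K\"ahler metric of holomorphic sectional curvature at most $-1$, and in which degrees?} The uniform bound is essential here, since even $\CC^n$ has complete K\"ahler metrics of pointwise negative holomorphic sectional curvature.

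The method of Carlson and Griffiths \cite{CG} treats the analogous problem for the Ricci curvature as soon as $d\geq n+2$. For the holomorphic sectional curvature, the usual constructions do not apply. Those of Grauert and Reckziegel \cite{GR}, Cowen \cite{Co} and Cheung \cite{Ch} start from a fibration over a negatively curved base, whereas $\PP^n\setminus D$ has finite fundamental group and so dominates no hyperbolic curve. Nor can one use logarithmic symmetric differentials, because there are none \cite{Di}. Mohsen's simply connected examples \cite{M} are compact complete intersections whose codimension is at least twice their dimension. See \cite{BG} for other recent constructions. We know of no earlier solution of the problem for any $n\geq2$ and any $d$, even among Hermitian metrics.

We solve the existence problem in all dimensions, and we determine the possible degrees in dimension two.

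\begin{main}
For each $n\geq2$ there is an integer $d_0(n)$ with the following property. Assume that
\begin{itemize}
\item[\textbf{(a)}] $d\geq d_0(n)$, or that
\item[\textbf{(b)}] $n=2$ and $d\geq5$.
\end{itemize}
Then there is a nonempty open set, in the Euclidean topology, of smooth hypersurfaces $D\subset\PP^n$ of degree $d$ such that $\PP^n\setminus D$ carries a complete K\"ahler metric of holomorphic sectional curvature at most $-1$.
\end{main}

Part \textbf{(b)} is sharp. A smooth plane curve of degree at most $4$ meets some line in at most two points (take an inflectional tangent if $d=3,4$), so its complement is not even hyperbolic.

The idea of the proof comes from the construction of hyperbolic hypersurfaces by Huynh \cite{H}, which extends a technique of Duval \cite{Du} and goes back to Zaidenberg \cite{Z}. Given hyperplanes $H_j=\{h_j=0\}$, one replaces an equation $s$ by $\epsilon s+\prod_{j\notin I}h_j^{n_j}$. This moves the trace of the hypersurface on the stratum $\cap_{j\in I}H_j$ and preserves its traces on the other hyperplanes. The strata can therefore be treated one at a time, while the remaining hyperplanes go on acting as barriers. In \cite{H} each step is controlled by the Brody Lemma, which produces no metric. Here a barrier is a singular K\"ahler potential that contributes negative curvature, and we switch it off before its singularities are reached. For \textbf{(a)}, the deformation makes the equation of $D$ large on a fine system of pieces of hyperplanes. For \textbf{(b)}, it opens the nodes of a union of $d$ lines at well separated scales. We use this idea but no theorem of \cite{Du,H,Z}.

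\section{Notations and preparation}

\subsection{Curvature along germs of curves}

Let $f\colon(\CC,0)\to M$ be a germ of holomorphic map to a complex manifold, with variable $\zeta$. For a smooth function $\varphi$ and a holomorphic function $g$ near $f(0)$, set
\[
\varphi_{pq}=\frac{\partial^{p+q}(\varphi\circ f)}{\partial\zeta^p\,\partial\bar\zeta^q}(0)\quad(0\leq p,q\leq2),\qquad
B(\varphi)=\varphi_{22},\qquad [g]=\big(|g'|^4+|g''|^2\big)^{1/4},
\]
where $g'=g_{10}$ and $g''=g_{20}$. These numbers depend only on the $2$-jet of $f$. Inequalities between them are asserted for all germs based in the region under consideration. The letters $c$, $C$ denote positive constants independent of the germ. If $\varphi$ is a function of $g_1,\dots,g_r$ whose derivatives of order at most $4$ are bounded, the chain rule gives
\begin{equation}\label{chain}
|\varphi_{pq}|\leq C\,([g_1]+\dots+[g_r])^{p+q}.
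\end{equation}

For a closed real $(1,1)$-form, locally written $\Omega=\ddb\varphi$, put $\Omega_{11}=\varphi_{11}$ and $B(\Omega)=B(\varphi)$. If $f'(0)=0$ and $f''(0)=v$, then $B(\Omega)=|v|^2_\Omega$. If $\Omega$ is K\"ahler, the expansion of $\varphi$ in normal coordinates gives
\begin{equation}\label{curv}
B(\Omega)=|\nabla f'|^2_\Omega-\mathrm{HSC}_\Omega(f')\,|f'|_\Omega^4 .
\end{equation}
We say that $\Omega$ is \textsl{negatively curved} at a point if $B(\Omega)>0$ for all nonconstant $2$-jets based there. This means exactly that $\Omega$ is positive and has negative holomorphic sectional curvature at that point. The linearity of $B$ is the K\"ahler form of the classical fact that sums of negatively curved metrics are negatively curved \cite{GR,W}.

Up to rescaling $\zeta$, the nonconstant $2$-jets based in a compact set form a compact set. We shall combine this with the following remark.
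\begin{equation}\label{compact}
\parbox{0.85\textwidth}{If $b_0\geq0$ and $b_1$ are continuous on a compact set and $b_1>0$ on $\{b_0=0\}$, then $Mb_0+b_1>0$ for all large $M$.}
\end{equation}

\begin{cut}
Let $\theta$, $\varphi$ be smooth, with $0\leq\theta\leq1$. Suppose that, for a given germ, $|\theta_{pq}|\leq\rho^{p+q}$ for $(p,q)\neq(0,0)$ and $|\varphi_{pq}|\leq MQ^{p+q}$ for all $p,q$. Then, for every $\eta>0$,
\[
|(\theta^4\varphi)_{pq}|\leq CM(\theta Q+\rho)^{p+q},\qquad
\big|B(\theta^4\varphi)-\theta^4B(\varphi)\big|\leq M\big(\eta\,\theta^4Q^4+C_\eta\,\rho^4\big),
\]
where $C$ is absolute and $C_\eta$ depends only on $\eta$.
\end{cut}

\begin{proof}
We have $|(\theta^4)_{pq}|\leq C\theta^{4-p-q}\rho^{p+q}$. Leibniz' formula gives the first estimate, and bounds the left-hand side of the second by $CM\sum_{j=1}^4\rho^j(\theta Q)^{4-j}$. Now use Young's inequality.
\end{proof}

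\subsection{The depth function}

Let $X=(X_0,\dots,X_n)$ be homogeneous coordinates and let $\omega=\ddb\log|X|^2$, so that $\mathrm{HSC}_\omega=2$. For a homogeneous polynomial $F$ of degree $d$, set $\|F\|=|F(X)|/|X|^d$. Assume that $F\neq0$ and $\|F\|<1$ on $\PP^n$, and let $D=\{F=0\}$. The \textsl{depth} is the positive function
\[
\tau=-\tfrac1d\log\|F\|^2
\]
on $\PP^n\setminus D$. Since $\ddb\tau=\omega$, we have, with norms and connection taken for $\omega$,
\[
\tau_{11}=|f'|^2,\qquad |\tau_{21}|\leq|\nabla f'|\,|f'|,\qquad \tau_{22}=B(\omega)=|\nabla f'|^2-2|f'|^4 .
\]
We measure germs by the three quantities
\[
J=\big(|f'|^4+|\nabla f'|^2\big)^{1/4},\qquad
V=\Big(\frac{|\tau_{10}|^4}{(1+\tau)^4}+\frac{|\tau_{20}|^2}{(1+\tau)^2}\Big)^{1/4},\qquad
R=V+\frac{J}{(1+\tau)^{1/4}} .
\]
Then $|\tau_{pq}|\leq2(1+\tau)R^{p+q}$ for $(p,q)\neq(0,0)$. So if a function $\chi$ of one variable satisfies $|\chi^{(k)}(\tau)|\leq M(1+\tau)^{-k}$ for $1\leq k\leq4$ at the base point, then
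\begin{equation}\label{depthcut}
|\chi(\tau)_{pq}|\leq CMR^{p+q}\qquad\big((p,q)\neq(0,0)\big),
\end{equation}
with $C$ absolute. For any smooth function $G$ of one variable, the chain rule gives
\begin{align}
B(G(\tau))&=\mathcal V_G+4G'''|\tau_{10}|^2\tau_{11}+G''\big(2\tau_{11}^2+4\re(\tau_{21}\tau_{01})\big)+G'B(\omega),\label{faa}\\
\mathcal V_G&:=G''|\tau_{20}|^2+2G'''\re(\tau_{20}\tau_{01}^2)+G''''|\tau_{10}|^4 .\notag
\end{align}
For the Carlson--Griffiths potential $G(t)=-\log(T+t)$, we find
\begin{equation}\label{poincare}
\mathcal V_G=\Big|\frac{\tau_{20}}{T+\tau}-\frac{2\tau_{10}^2}{(T+\tau)^2}\Big|^2+\frac{2|\tau_{10}|^4}{(T+\tau)^4}
\geq\frac15\Big(\frac{|\tau_{10}|^4}{(T+\tau)^4}+\frac{|\tau_{20}|^2}{(T+\tau)^2}\Big).
\end{equation}

\begin{crit}
Let $\Omega$ be a smooth closed real $(1,1)$-form on $\PP^n\setminus D$. Suppose that for every germ there is a number $Q\geq V+J$ with
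\[
B(\Omega)\geq c\,Q^4,\qquad \Omega_{11}\leq C\,Q^2 .
\]
Then a positive multiple of $\Omega$ is a complete K\"ahler metric with $\mathrm{HSC}\leq-1$.
\end{crit}

\begin{proof}
Germs with $f'(0)=0$ give $|v|_\Omega^2\geq c\big(|v|^2_\omega+|\partial\tau(v)|^2/(1+\tau)^2\big)$. Thus $\Omega$ is K\"ahler, and it is complete because the proper function $\log(1+\tau)$ is Lipschitz. Germs with $\nabla f'=0$ for $\Omega$ give $\mathrm{HSC}_\Omega\leq-c/C^2$, by \eqref{curv}.
\end{proof}

\section{Starting lemmas}

The first two lemmas serve for part \textbf{(a)}, and the last two for part \textbf{(b)}.

\begin{lem}\label{radial}
There are a smooth function $G$ on $[0,\infty)$ and constants $c_0,C_0,\tau_0>0$, all independent of $F$ and $d$, such that $|G(\tau)_{11}|\leq C_0(V+J)^2$ and
\[
B(G(\tau))\geq c_0(V^4+J^4)-C_0|f'|^4 .
\]
Where $\tau\leq2\tau_0$, the last term can be omitted.
\end{lem}

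\begin{proof}
Take $k=3000$ and
\[
G(t)=\big(\tfrac32+k^{-2}\big)t-\log(1+t)+k^{-3}e^{-kt}.
\]
Then $\frac12\leq G'\leq2$ and $|G^{(j)}(t)|\leq C(1+t)^{-j}$ for $2\leq j\leq4$. This gives the bound on $G(\tau)_{11}$. The exponential contributes $k^{-1}e^{-k\tau}|\tau_{20}-k\tau_{10}^2|^2\geq0$ to $\mathcal V_G$. Hence \eqref{faa} and \eqref{poincare} give
\[
B(G(\tau))\geq\tfrac15V^4+\tfrac12|\nabla f'|^2-C\big(V^2|f'|^2+V|f'|\,|\nabla f'|+|f'|^4\big),
\]
and the general estimate follows by Young's inequality.

At $t=0$ we have $(G',G'',G''',G'''')=(\frac12,\,1+\frac1k,\,-3,\,6+k)$. Write $x=|\tau_{10}|$, $y=|\tau_{20}|$, $a=|f'|$, $e=|\nabla f'|$. With these coefficients, the right-hand side of \eqref{faa} is at least
\[
y^2-6yx^2+(6+k)x^4-12x^2a^2+a^4-8eax+\tfrac12e^2 .
\]
Since $6yx^2\leq\frac12y^2+18x^4$, $8eax\leq\frac14e^2+64a^2x^2$ and $76a^2x^2\leq\frac12a^4+2888x^4$, this is at least $\frac14(x^4+y^2+a^4+e^2)$. The last assertion follows by continuity of the coefficients.
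\end{proof}

\begin{lem}\label{lattice}
There are a closed discrete set $\Gamma\subset\CC$ and a smooth function $\Psi$ on $\CC\setminus\Gamma$ with the following property. For every holomorphic function $g$ and every germ with $g(f(0))\notin\Gamma$, there is a number $Q\geq c|g'|$ such that
\[
|\Psi(g)_{pq}|\leq CQ^{p+q},\qquad B(\Psi(g))\geq c\,Q^4-|g''|^2 .
\]
The constants are absolute.
\end{lem}

\begin{proof}
Let $\pi\colon\Sigma\to\CC/\mathbb{Z}[i]$ be a double cover branched at two points, and let $\Gamma\subset\CC$ be the preimage of these points. The curve $\Sigma$ has genus $2$. Scale its hyperbolic metric $\gamma$ so that $\gamma=\pi^*(i\,dw\wedge d\bar w)+\ddb\Psi$ for a smooth function $\Psi$ on $\Sigma$. We may take $\Psi$ invariant under the involution, and so regard it as a function on $\CC\setminus\Gamma$. Lift $g\circ f$ to a germ $\tilde f$ in $\Sigma$, and put $Q=(|\tilde f'|_\gamma^4+|\nabla\tilde f'|_\gamma^2)^{1/4}$. The estimates follow from \eqref{chain}, \eqref{curv} and the compactness of $\Sigma$.
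\end{proof}

Now let $H_j=\{h_j=0\}$, $1\leq j\leq d$, be $d\geq5$ lines in $\PP^2$ with no triple point, and let $F=h_1\cdots h_d$, scaled so that $\|F\|<1$. Let $\mathcal E=\RR^d/\RR(1,\dots,1)$, with the quotient Euclidean norm, and let $e_j\in\mathcal E$ be the images of the basis vectors. Note that $\langle e_j,e_k\rangle=-|e_j|^2/(d-1)$ for $j\neq k$. The map
\[
s=-\sum_j\log\|h_j\|^2\,e_j\colon\ \PP^2\setminus D\longrightarrow\mathcal E
\]
is pluriharmonic. Write $s'=s_{10}$ and $s''=s_{20}$; they vanish together only for constant $2$-jets. The image of $s$ stays at bounded distance from the union of the cones $\mathcal C_{jk}=\RR_{\geq0}e_j+\RR_{\geq0}e_k$, and $|s|$ is comparable to $\tau$ when $\tau$ is large. Put
\[
W=\big(|s'|^4/|s|^4+|s''|^2/|s|^2\big)^{1/4}.
\]
Near any point of $\PP^2$, the depth $\tau$ is the sum of a linear function of $s$ and of a smooth function. Therefore
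\begin{equation}\label{VW}
V^4\leq C(W^4+\tau^{-2}J^4)\qquad(\tau\text{ large}).
\end{equation}
The potential $|s|^2$ satisfies $B(|s|^2)=2|s''|^2\geq0$, but it grows too fast to be cut off. We need a substitute of subquadratic growth.

\begin{lem}\label{lines}
There are a number $\nu\in(1,2)$ and a smooth function $\Phi$ on the complement of the $d$ lines such that $\ddb\Phi$ is negatively curved everywhere and, for large $\tau$,
\[
B(\Phi)\geq c\,\tau^\nu W^4,\qquad|\Phi_{pq}|\leq C\tau^\nu W^{p+q}.
\]
\end{lem}

\begin{proof}
For a function $\Pi$ on $\mathcal E\setminus\{0\}$ and $w\in\mathcal E\otimes\CC$, let $\Pi^{(4)}(\sigma;w)$ denote the fourth differential of $\Pi$ at $\sigma$, evaluated on $(w,w,\bar w,\bar w)$.

\begin{claim}\label{fan}
There is a smooth function $L$ on $\mathcal E\setminus\{0\}$, with $L(t\sigma)=L(\sigma)+\log t$ for $t>0$, such that $\Pi=-|\sigma|^2L$ satisfies $\Pi^{(4)}(\sigma;w)>0$ whenever $0\neq\sigma\in\mathcal C_{jk}$ and $0\neq w\in\CC e_j+\CC e_k$.
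\end{claim}

We first define $\Pi$ on the cones. For $\sigma=ae_j+be_k$, put $\alpha=a+\kappa b$ and $\beta=b+\kappa a$. For small $\kappa>0$ we have $|\sigma|^2=c_1(\alpha^2+\beta^2)-2c_2\alpha\beta$ with $0<c_2<c_1$. Set
\[
\Pi=-c_1(\alpha^2\log\alpha+\beta^2\log\beta)+2c_2\,\alpha\beta\log(\alpha+\beta)+\lambda\,ab,
\]
where $\lambda\in\RR$ will be chosen below. The definitions agree on the common rays, and
\begin{equation}\label{homog}
\Pi(t\sigma)=t^2\big(\Pi(\sigma)-|\sigma|^2\log t\big).
\end{equation}
Let $u=\alpha(w)$, $v=\beta(w)$, and let $I$ be the fourth differential of $\alpha\beta\log(\alpha+\beta)$ on $(w,w,\bar w,\bar w)$. If $u+v=0$, then $I=0$. Otherwise normalize $\alpha+\beta=u+v=1$ and write $u=\alpha+r$, $v=\beta-r$. Leibniz' formula gives
\begin{align*}
I&=-6\alpha\beta+8\re(u\beta+v\alpha)-4\re(uv)-8\re(u\bar v)\\
&=-2\alpha\beta-4(\beta-\alpha)\re r+12(\re r)^2+4(\im r)^2\ \geq\ -2\alpha\beta-\tfrac13(\beta-\alpha)^2\ \geq\ -\tfrac12 .
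\end{align*}
By homogeneity and the Cauchy--Schwarz inequality, in general
\[
I\geq-\frac{|u+v|^4}{2(\alpha+\beta)^2}\geq-\Big(\frac{|u|^4}{\alpha^2}+\frac{|v|^4}{\beta^2}\Big).
\]
Hence $\Pi^{(4)}(\sigma;w)\geq2(c_1-c_2)\big(|u|^4/\alpha^2+|v|^4/\beta^2\big)>0$.

It remains to extend $\Pi$ smoothly. Locally, this is an issue only along the rays, say along $\RR_{>0}e_1$. The vector $e_k+e_1/(d-1)$ is orthogonal to $e_1$. By \eqref{homog}, the derivative of $\Pi|_{\mathcal C_{1k}}$ in this direction at $ae_1$ equals $(\lambda-\lambda_0)a$ for a constant $\lambda_0$, which by symmetry is the same for all rays and cones. Take $\lambda=\lambda_0$. With $\ell(\sigma)=\sigma_1-\frac1{d-1}\sum_{l\geq2}\sigma_l$, we then have
\[
\Pi(\sigma)=\Pi\big(\ell(\sigma)e_1\big)+b^2\rho(a,b)\qquad(\sigma=ae_1+be_k),
\]
where $\rho$ is smooth near $\{a>0,\ b=0\}$. For each $k\geq2$, choose distinct indices $k',k''\notin\{1,k\}$. The product $(\sigma_k-\sigma_{k'})(\sigma_k-\sigma_{k''})$ equals $b^2$ on $\mathcal C_{1k}$ and vanishes on the other cones $\mathcal C_{1l}$. Thus
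\[
\Pi\big(\ell(\sigma)e_1\big)+\sum_{k\geq2}(\sigma_k-\sigma_{k'})(\sigma_k-\sigma_{k''})\,\rho(\sigma_1-\sigma_{k'},\sigma_k-\sigma_{k'})
\]
is a smooth extension near the ray. A partition of unity gives an extension to the unit sphere, and \eqref{homog} extends it to $\mathcal E\setminus\{0\}$. The claim is proved.

\begin{claim}\label{dichotomy}
There are $c,t_1>0$ such that every germ based in $\{\tau\geq t_1\}$ satisfies
\[
|s''|\geq c|s'|^2\qquad\text{or}\qquad\Pi^{(4)}(s/|s|;s')\geq c|s'|^4 .
\]
\end{claim}

Otherwise there is a sequence of germs, with base points tending to some $A\in D$, such that $|s'|=1$, $s'\to w$, $s''\to0$, $s/|s|\to\sigma$ and $\Pi^{(4)}(\sigma;w)\leq0$. We may assume that $A\in H_1$ and $A\notin H_j$ for $j\geq3$. Use the coordinates $z_1=h_1/h_3$ and $z_2=h_2/h_3$. The numbers $[\log z_1]$ and $[\log z_2]$ are bounded, so $z_1',z_1''\to0$.

If $A\in H_2$, then $z_2'\to0$ as well, whence $\sigma\in\mathcal C_{12}$ and $w\in\CC e_1+\CC e_2$. If $A\notin H_2$, then $\sigma\in\RR_{>0}e_1$, and a subsequence of the $2$-jets converges to a $2$-jet in $H_1$. Let $a\neq0$ be the value of $z_2$ at $H_1\cap H_4$. The limit satisfies $(\log z_2)''=(\log(z_2-a))''=0$, that is, $z_2z_2''=z_2'^2=(z_2-a)z_2''$. So $z_2'=0$ and $w\in\CC e_1$. Both cases contradict Claim~\ref{fan}.

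\begin{claim}\label{conic}
There is a quadratic form $\mathsf q$ such that, for every nonconstant $2$-jet with $s''=0$, the function $\mathsf q\circ f$ vanishes to order exactly $2$.
\end{claim}

The points $h_1,\dots,h_5$ of the dual plane lie on a unique conic, which is smooth. Let $\mathsf q$ be an equation of its dual conic. If $s''=0$, we can choose a lift $\tilde f=v_0+\zeta v_1+\frac12\zeta^2v_2+\cdots$ of $f$ to $\CC^3$ such that $(\log h_j\circ\tilde f)''(0)=0$ for all $j$. This says that the quadratic form $h\mapsto h(v_0)h(v_2)-h(v_1)^2$ vanishes at every $h_j$. If this form is zero, then $v_1$ and $v_2$ are multiples of $v_0$, and the $2$-jet is constant. Otherwise it defines the smooth conic above. Then $(v_0,v_1,v_2)$ is a basis, and in the corresponding coordinates $\mathsf q$ is a nonzero multiple of $4Y_0Y_2-Y_1^2$. On $\tilde f$, the latter equals $\zeta^2+O(\zeta^3)$. This proves the claim.

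\smallskip
We now construct $\Phi$. Let $L^\flat$ be a smooth function on $\PP^2\setminus D$ equal to $L(s)$ near $\{\tau\geq t_1\}$. Let $\vartheta\geq0$ be a smooth function, equal to $1$ on $\{\tau\leq t_1\}$ and supported in some $\{\tau\leq t_2\}$. Set
\[
\Phi=|s|^2e^{-\eta L^\flat}+\eta M\vartheta\|\mathsf q\|^2,\qquad\Phi_1=-|s|^2L^\flat+M\vartheta\|\mathsf q\|^2,\qquad\nu=2-\eta .
\]
Consider nonconstant $2$-jets with $s''=0$. By Claim~\ref{conic}, $B(\vartheta\|\mathsf q\|^2)$ is nonnegative on them, and positive where $\tau\leq t_1$. By Claim~\ref{dichotomy}, $B(-|s|^2L^\flat)=\Pi^{(4)}(s;s')$ is positive on them where $\tau\geq t_1$. So we can fix $M$ with $B(\Phi_1)>0$ on all these jets. On the compact set $\{\tau\leq t_2\}$ we have $\Phi=|s|^2+\eta\Phi_1+O(\eta^2)$ in the $C^4$ norm. By \eqref{compact}, $B(\Phi)\geq(c\eta-C\eta^2)J^4$ there for small $\eta$.

On $\{\tau>t_2\}$, the function $\Phi$ is a homogeneous function of $s$ of degree $\nu$, which equals $|\sigma|^2+\eta\Pi+O(\eta^2)$ in the $C^4$ norm near the unit sphere. Put $w_1=s'/|s|$ and $w_2=s''/|s|$. Since $s$ is pluriharmonic,
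\begin{align*}
|s|^{-\nu}B(\Phi)&\geq(2-C\eta)|w_2|^2-C\eta|w_2||w_1|^2+\eta\,\Pi^{(4)}(s/|s|;w_1)-C\eta^2|w_1|^4\\
&\geq|w_2|^2+\eta\,\Pi^{(4)}(s/|s|;w_1)-C\eta^2|w_1|^4 .
\end{align*}
In both cases of Claim~\ref{dichotomy}, this is at least $c\eta W^4$ when $\eta$ is small. The bound on $\Phi_{pq}$ follows from homogeneity.
\end{proof}

The last lemma provides barriers on a line, with enough freedom to match their values at the nodes.

\begin{lem}\label{cones}
Let $P_0,P_1,\dots,P_k$ be distinct points of $\PP^1$, with $k\geq3$. For every large $\Lambda$, and then for every large multiple $m$ of $4$, there is a continuous function $u$ on $\PP^1$ such that:
\begin{itemize}
\item[\textbf{(1)}] $u(P_0)=\Lambda$ and $u(P_1)=\dots=u(P_k)=0$;
\item[\textbf{(2)}] outside $P_1,\dots,P_k$, the function $u$ is smooth and $\omega+\ddb u$ is negatively curved;
\item[\textbf{(3)}] the same holds at each $P_l$, $l\geq1$, after the substitution $x=\xi^m$, where $x$ is a coordinate centered at $P_l$.
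\end{itemize}
\end{lem}

\begin{proof}
Let $\gamma_0$ be the hyperbolic orbifold metric, of Gaussian curvature $-1$, with orders $4$ at $P_1,\dots,P_k$. It exists because $\frac34k>2$. For $1\leq j\leq k$, let $\gamma_j$ be the one in which the order at $P_j$ is raised to $m$. The areas of these metrics lie between two positive constants. Let $\mu_j$ be the probability measure proportional to $\gamma_j$. With the chordal distance $\dist\leq1$, put
\[
u_j(z)=\int\log\dist(z,w)^2\,d\mu_j(w)\leq0 .
\]
Then $\omega+\ddb u_j$ is a positive multiple of $\gamma_j$, and $u_j$ is smooth in the orbifold charts.

Fix $j\geq1$ and let $m\to\infty$. By the Schwarz lemma, $\gamma_j$ lies between $\gamma_0$ and the hyperbolic metric in which $P_j$ is a cusp. So $u_j(P_l)$ stays bounded for $l\neq j$. On the other hand, if $m_l$ denotes the order at $P_l$, the curvature equation integrates to
\[
\gamma_j=a\,e^{\chi u_j}\prod_{l=1}^k\dist(\cdot,P_l)^{2/m_l-2}\,\omega,\qquad\chi=\sum_{l=1}^k\Big(1-\frac1{m_l}\Big)-2\in(0,k).
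\]
The constant $a>0$ is bounded away from zero, because $\gamma_j\geq\gamma_0$ at $P_0$. The means of $u_j$ on small circles around $P_j$ are at least $u_j(P_j)-C$. By Jensen's inequality, the area of $\gamma_j$ is therefore at least $c\,m\,e^{\chi u_j(P_j)}$. It follows that $u_j(P_j)\to-\infty$.

Let $v_j=\big(u_j(P_0)-u_j(P_l)\big)_{1\leq l\leq k}\in\RR^k$. We have shown that the $j$-th coordinate of $v_j-v_0$ tends to $+\infty$ while the others stay bounded. Suppose that $\Lambda$ exceeds all coordinates of $v_0$. For large $m$ we can then write $(\Lambda,\dots,\Lambda)=\sum_{j=0}^kt_jv_j$ with all $t_j>0$ and $\sum t_j=1$. Take $u=\sum t_ju_j+\mathrm{const}$. Properties \textbf{(1)} and \textbf{(2)} are clear. In the chart $\xi$ at $P_l$, all the $\gamma_j$ satisfy $B\geq0$ and $\gamma_l$ is negatively curved, which gives \textbf{(3)}.
\end{proof}

\section{Proof of the Main Theorem}

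\subsection{Hypersurfaces of large degree}

By Lemma~\ref{radial}, the potential $G(\tau)$ is already satisfactory where $\tau\leq2\tau_0$. Elsewhere we shall correct it by rapidly oscillating copies of $\Psi$. These are singular along pieces of hyperplanes, which play a role similar to that of the labyrinths in \cite{G}. The problem is to find $F$ such that $\tau<\tau_0$ on all these pieces.

Put $r=e^{-\tau_0/2}$. A homogeneous polynomial $F$ of degree $d\geq1$ is \textsl{adapted} to a compact set $Z\subset\PP^n$ if
\[
\|F\|<1\ \text{ on }\PP^n,\qquad\|F\|>r^d\ \text{ on }Z .
\]
This is an open condition, and it is stable under products.

\begin{lem}\label{deformation}
Let $F$, of degree $d$, be adapted to $Z$. There is $\varrho>0$ with the following property. Let $H_j=\{h_j=0\}$, $1\leq j\leq q$, be any finite family of hyperplanes, and let $P_j\subset H_j$ be compact sets of diameter less than $\varrho$ such that $P_j\cap H_l=\emptyset$ for $l\neq j$. Then, for every large $k$, some polynomial of degree $kd$ is adapted to $Z\cup P_1\cup\dots\cup P_q$.
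\end{lem}

\begin{proof}
Choose $r^d<a<b<\mu<1$ with $\|F\|\geq\mu$ on $Z$. By uniform continuity, we can choose $\varrho$ so that every compact set $P$ of diameter less than $\varrho$ has two properties. First, either $\|F\|>r^d$ on all of $P$, or $\|F\|<a$ on all of $P$. Second, there is a linear form $\ell$ with $\|\ell^d\|\leq b$ on $\PP^n$ and $\|\ell^d\|>a$ on $P$; one takes $\ell$ with maximal norm at a point of $P$.

Let $I$ be the set of indices $j$ such that $\|F\|\leq r^d$ somewhere on $P_j$, and let $\ell_j$ be the linear form attached to $P_j$. Set
\[
F_k=F^k+\sum_{j\in I}\ell_j^{\,kd-q+1}\prod_{l\neq j}h_l .
\]
The sum has norm $O(b^k)$. So for large $k$ we have $\|F_k\|<1$ on $\PP^n$, and $\|F_k\|\geq\mu^k-O(b^k)>r^{kd}$ on $Z$. On $H_j$, every term of the sum with index different from $j$ vanishes. If $j\notin I$, then $\|F_k\|=\|F\|^k>r^{kd}$ on $P_j$. If $j\in I$, then on $P_j$ we have $\|F_k\|\geq c\,a_j^k-a^k$, where $a_j=\min_{P_j}\|\ell_j^d\|>a$. This too exceeds $r^{kd}$ for large $k$.
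\end{proof}

\begin{proof}[Proof of part \textbf{(a)}]
Let $K_j=\{|X_j|=\max_l|X_l|\}$ and $K_j'=\{2|X_j|\geq\max_l|X_l|\}$. Consider the $N=n(n+1)$ functions $z_{lj}=X_l/X_j$, $l\neq j$. Fix $C_1$ such that
\[
|z_{lj}''|^2\leq C_1J^4\ \text{ on }K_j',\qquad|f'|^4\leq C_1\sum_{l\neq j}|z_{lj}'|^4\ \text{ on }K_j,
\]
and put $\kappa=c_0/(4NC_1)$. Fix also a smooth function $\theta\colon\RR\to[0,1]$, equal to $0$ on $(-\infty,\tau_0]$ and to $1$ on $[2\tau_0,\infty)$.

\smallskip
\textbf{Start of the induction.} We perform one step for each $z_{lj}$. Throughout, we keep a compact set $Z$ and two polynomials of coprime degrees adapted to it. Initially $Z=\emptyset$, and both polynomials are small linear forms.

\smallskip
\textbf{The step for $z=z_{lj}$.} Let $\varrho$ be a number given by Lemma~\ref{deformation} for both current polynomials. Choose finitely many smooth functions $\theta_\alpha\geq0$, with supports in $K_j'$ of diameter less than $\varrho$, such that $\sum\theta_\alpha^4\leq1$ everywhere and $\sum\theta_\alpha^4=1$ on $K_j$. Choose $w_\alpha\in\CC$ such that the sets $\Gamma-w_\alpha$ are pairwise disjoint. For $\delta>0$, and for the depth $\tau$ of an \emph{arbitrary} polynomial of norm less than $1$, set
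\[
\Theta_\alpha=\theta(\tau)\,\theta_\alpha,\qquad
\varphi_{lj}=\kappa\delta^2\sum_\alpha\Theta_\alpha^4\,\Psi(z/\delta+w_\alpha).
\]
By \eqref{depthcut}, $|(\Theta_\alpha)_{pq}|\leq C(V+J)^{p+q}$, where $C$ depends on the $\theta_\alpha$ but neither on $\delta$ nor on the polynomial. Let $Q_\alpha\geq c|z'|/\delta$ be given by Lemma~\ref{lattice} for $g=z/\delta+w_\alpha$. Away from the singular sets $\supp\Theta_\alpha\cap\{z\in\delta(\Gamma-w_\alpha)\}$, the Cut-off Lemma gives
\[
B(\varphi_{lj})\geq c\,\kappa\delta^2\sum_\alpha\Theta_\alpha^4Q_\alpha^4-\kappa C_1J^4-C\delta^2(V^4+J^4).
\]
Here $\delta^2Q_\alpha^4\geq c\,\delta^{-2}|z'|^4$. Hence we can fix $\delta$ so small that, for some $c'>0$ and for every polynomial,
\begin{equation}\label{step}
B(\varphi_{lj})\geq c'\sum_\alpha\Theta_\alpha^4Q_\alpha^4+C_0C_1|z'|^4\sum_\alpha\Theta_\alpha^4-\frac{c_0}{2N}(V^4+J^4).
\end{equation}

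Consider the nonempty sets $\supp\theta_\alpha\cap\{X_l=wX_j\}$ with $w\in\delta(\Gamma-w_\alpha)$. There are finitely many of them, and they lie in distinct hyperplanes of a pencil. They avoid the base locus of this pencil, since $X_j\neq0$ on $K_j'$. So Lemma~\ref{deformation} applies. We add these sets to $Z$ and update the two polynomials, using two distinct large primes for $k$ so that the degrees remain coprime.

\smallskip
\textbf{Conclusion.} After $N$ steps, products of powers of the two polynomials give polynomials adapted to $Z$ in every large degree $d$. By openness, there is a nonempty open set of adapted polynomials $F$ of degree $d$ for which $D$ is smooth. For such an $F$ we have $\tau<\tau_0$ on $Z$, so $\theta(\tau)$ vanishes near $Z$. Thus
\[
\Omega=\ddb\Big(G(\tau)+\sum_{l\neq j}\varphi_{lj}\Big)
\]
is smooth on $\PP^n\setminus D$. Add the inequalities \eqref{step} to that of Lemma~\ref{radial}. On $K_j\cap\{\tau\geq2\tau_0\}$, the terms $C_0C_1|z_{lj}'|^4$ absorb $-C_0|f'|^4$. Hence $B(\Omega)\geq cQ^4$ everywhere, where $Q=V+J+\sum\Theta_\alpha Q_\alpha$ and the sum runs over all steps. Lemma~\ref{radial} and the Cut-off Lemma also give $\Omega_{11}\leq CQ^2$. The Curvature Criterion finishes the proof.
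\end{proof}

\subsection{Plane curves of degree at least five}

Let $F_0=h_1\cdots h_d$ define a union $D_0$ of $d\geq5$ lines without triple point, with $\|F_0\|<1$. For each node $A$ of $D_0$, choose a linear form $\ell_A$ with $\ell_A(A)\neq0$. The holomorphic Morse lemma with parameters gives small disjoint balls $U_A$ around the nodes, and coordinates $(x,y)$ near $\overline{U_A}$ depending holomorphically on $F$ near $F_0$, such that
\[
\widehat F:=F/\ell_A^d=xy-\epsilon_A(F).
\]
The differential of $\epsilon_A$ at $F_0$ is $g\mapsto-(g/\ell_A^d)(A)$. The polynomial
\[
g_A=\ell_A^2\prod_{j\,:\,A\notin H_j}h_j
\]
vanishes at every node except $A$. Hence $F\mapsto(\epsilon_A(F))_A$ is a submersion at $F_0$, and the nodes can be opened independently. If $F$ is close to $F_0$ and no $\epsilon_A$ vanishes, then $D$ is smooth.

Once $A$ is opened, the axes $\{xy=0\}$ lie in the complement of $D$ and can no longer carry singularities of a potential. But they lie in the set
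\[
E_A=U_A\cap\big\{\tfrac12|\epsilon_A|<|\widehat F|<2|\epsilon_A|\big\},
\]
which occupies only a bounded range of depths. In that range we shall do without the barrier at $A$. This is possible because every line keeps at least $d-2\geq3$ other nodes. From now on, $\tau$ is the depth of $F$.

\begin{lem}\label{model}
There are constants $c,C,\tau_1$ and, for each node $A$ and each $F$ near $F_0$, a function $u_A$ on $\PP^2$ with the following properties.
\begin{itemize}
\item[\textbf{(1)}] $u_A$ is smooth outside the axes $\{xy=0\}\cap U_{A'}$, $A'\neq A$. On compact subsets of $\PP^2\setminus D_0$ it depends continuously on $F$ at $F_0$, in the $C^4$ norm.
\item[\textbf{(2)}] For each germ based at a point of $\PP^2\setminus D$ with $\tau\geq\tau_1$, outside $\cup_{A'\neq A}E_{A'}$, there is a number $K_A\geq J$ such that
\[
|(u_A)_{pq}|\leq C(K_A+V)^{p+q},\qquad B(\omega)+B(u_A)\geq c\,K_A^4-CV^4 .
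\]
\end{itemize}
\end{lem}

\begin{proof}
Apply Lemma~\ref{cones} to each line, with the same $\Lambda$ and $m$. For $P_1,\dots,P_k$ we take the nodes on the line other than $A$. We take $P_0=A$ if the line contains $A$, and any further point otherwise. The resulting functions agree at the nodes, and so define a continuous function $u_0$ on $D_0$.

Near a node $A'$, let $\varpi$ be a potential of $\omega$ vanishing at $A'$. For $F=F_0$, let $\varphi_1(x)$ and $\varphi_2(y)$ be the restrictions of $\varpi+u_0-u_0(A')$ to the two axes. These functions of one variable vanish at $0$, and we keep them fixed when $F$ varies. Let $\chi_{A'}$ be a cut-off function supported in $U_{A'}$ and equal to $1$ near the closure of a smaller ball $U'_{A'}$. Let $v$ be a smooth function on $\PP^2$ equal to $u_0$ on $D_0\setminus\cup U'_{A'}$. Set
\[
u_A=\sum_{A'}\chi_{A'}\big(u_0(A')+\varphi_1(x)+\varphi_2(y)-\varpi\big)+\Big(1-\sum_{A'}\chi_{A'}\Big)v+M\|F_0\|^2+M'\|F_0\|^4,
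\]
where $A'$ runs over all nodes, including $A$. Property \textbf{(1)} is clear, and $u_A=u_0$ on $D_0$ when $F=F_0$. For large $\tau_1$ and $F$ near $F_0$, the set $\{\tau\geq\tau_1\}$ lies in any given neighborhood of $D_0$. So it suffices to prove \textbf{(2)} near $D_0$.

\smallskip
\textbf{Case 1: the base point lies in $U'_{A'}$ with $A'\neq A$.} Use the coordinates $x^{1/m}$, $y^{1/m}$. In these coordinates $\ddb(\varphi_1+\varphi_2)$ is smooth and negatively curved. When $F=F_0$, the last two terms of $u_A$ vanish along the axes to order at least $2m>4$. So, whatever $M$ and $M'$ are, $\omega+\ddb u_A$ is negatively curved near the axes, uniformly for $F$ near $F_0$. This gives \textbf{(2)} with $K_A=J+[x^{1/m}]+[y^{1/m}]$.

\smallskip
\textbf{Case 2: the base point is near the compact set $D_1=D_0\setminus\cup_{A'\neq A}U'_{A'}$.} Near $D_1$, let $u^\flat$ be obtained from $u_A$ by deleting, for each $A'\neq A$, the term $\chi_{A'}\varphi_1(x)$ along $\{x=0\}$ and the term $\chi_{A'}\varphi_2(y)$ along $\{y=0\}$. Then $u^\flat$ is smooth and depends continuously on $F$.

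First take $F=F_0$, so that $u^\flat=u_0$ on $D_0$. Consider nonconstant $2$-jets based on $D_1$, and write $F_0'$, $F_0''$ for the derivatives of $F_0\circ f$ in a local frame. Suppose that $F_0'=F_0''=0$. Then the jet either lies in one of the lines or is based at $A$, and $B(\omega)+B(u^\flat)$ does not depend on $M$, $M'$. It is positive: in the first case by Lemma~\ref{cones}, and in the second because it equals $B(\varphi_1)+B(\varphi_2)$. Next, if $F_0'=0$, then $B(\|F_0\|^2)$ is a positive multiple of $|F_0''|^2$. Finally, $B(\|F_0\|^4)$ is always a positive multiple of $|F_0'|^4$. Applying \eqref{compact} twice, we choose $M$ and then $M'$ so that $\omega+\ddb u^\flat$ is negatively curved along $D_1$. By continuity,
\begin{equation}\label{flat}
B(\omega)+B(u^\flat)\geq cJ^4
\end{equation}
near $D_1$, for all $F$ near $F_0$.

It remains to estimate a deleted term, say $\chi_{A'}\varphi_1(x)$, where $|x|$ is small and $|y|\geq c$. As a function of $\log x$, the function $\varphi_1$ and its derivatives are $O(|x|^{1/m})$. Hence
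\[
\big|(\chi_{A'}\varphi_1)_{pq}\big|\leq C|x|^{1/m}\big([\log x]+J\big)^{p+q}.
\]
Put $\rho=\widehat F/(\widehat F+\epsilon_{A'})=\widehat F/(xy)$. Outside $E_{A'}$ we have $|\rho|\leq2$. With $\lambda=\log\widehat F$,
\[
(\log xy)'=\rho\lambda',\qquad(\log xy)''=\rho\lambda''+\rho(1-\rho)\lambda'^2,\qquad[\lambda]\leq C(\tau V+J).
\]
So $[\log x]\leq C(|\rho|^{1/2}\tau V+J)$. Moreover
\[
|x|^{1/(4m)}|\rho|^{1/2}\leq C|x\rho|^{1/(4m)}\leq C|\widehat F|^{1/(4m)}\leq C/\tau .
\]
Since $p+q\leq4$, we obtain
\[
\big|(\chi_{A'}\varphi_1)_{pq}\big|\leq C\big(V+|x|^{1/(4m)}J\big)^{p+q}.
\]
As $|x|$ is small, this estimate and \eqref{flat} give \textbf{(2)} with $K_A=J$.
\end{proof}

\begin{proof}[Proof of part \textbf{(b)}]
\textbf{Opening the nodes one at a time.} Enumerate the nodes as $A_1,\dots,A_N$. Fix smooth functions $\vartheta_k\colon\RR\to[0,1]$ with $\sum\vartheta_k^4=1$, such that $\vartheta_k=1$ on $[3k-1,3k+1]$, $\vartheta_1=1$ on $(-\infty,4]$ and $\vartheta_N=1$ on $[3N-1,\infty)$. For a large number $S$, consider the polynomials $F$ near $F_0$ such that
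\begin{equation}\label{scales}
\Big|\log|\epsilon_{A_k}(F)|+\tfrac d2Se^{3k}\Big|<1\qquad(1\leq k\leq N).
\end{equation}
They define smooth curves and form an open set, which meets any given neighborhood of $F_0$ once $S$ is large. Put
\[
\theta_k=\vartheta_k\big(\log(\tau/S)\big),\qquad u=\sum_k\theta_k^4\,u_{A_k},\qquad K=\Big(\sum_k\theta_k^4K_{A_k}^4\Big)^{1/4}\geq J .
\]
On $E_{A_k}$ we have $\tau=Se^{3k}+O(1)$, so the supports of the $\theta_l$ with $l\neq k$ miss $E_{A_k}$. Therefore $u$ is smooth on $\PP^2\setminus D$, and Lemma~\ref{model} applies to each summand on its support. By \eqref{depthcut} and the Cut-off Lemma,
\begin{equation}\label{mix}
|u_{pq}|\leq C(K+V)^{p+q},\qquad B(\omega)+B(u)\geq cK^4-CV^4\qquad(\tau\geq\tau_1).
\end{equation}
Here we have enlarged $\tau_1$ to absorb an error $CJ^4/\tau$. The constants do not depend on $S$ or $F$. The same estimates hold for $F=F_0$, with $u=u_{A_1}$ and $K=K_{A_1}$.

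\smallskip
\textbf{The potential near $D$.} Let $\nu$ and $\Phi$ be given by Lemma~\ref{lines} for $F_0$. For a large number $T$, put $b=T^{1+\nu/2}$, so that $T^\nu\ll b\ll T^2$. We now take
\[
G(t)=b\big(t/T-\log(1+t/T)\big),\qquad\Xi=G(\tau)+G'(\tau)\,u .
\]
Then $G'(t)=bt/(T(T+t))$, and $|G^{(j+1)}(t)|\leq CG'(t)/t^j$ for $1\leq j\leq4$. By \eqref{faa}, \eqref{depthcut} and Leibniz' formula, $B(\Xi)$ differs from $\mathcal V_G+G'(\tau)\big(B(\omega)+B(u)\big)$ by at most
\[
CG'(\tau)\sum_{j=1}^4R^j(K+V)^{4-j}.
\]
Use \eqref{mix} and Young's inequality, and enlarge $\tau_1$ again. We get
\begin{equation}\label{xi}
B(\Xi)\geq\mathcal V_G+G'(\tau)\,(cK^4-CV^4)\qquad(\tau\geq\tau_1),
\end{equation}
with $c$, $C$, $\tau_1$ independent of $T$, $S$ and $F$. By \eqref{poincare}, $\mathcal V_G\geq0$ everywhere. For $\tau\geq T$ we have $\mathcal V_G\geq cbV^4$ and $b/(2T)\leq G'\leq b/T$. So, for large $T$,
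\begin{equation}\label{deep}
B(\Xi)\geq c\,b\,\big(V^4+K^4/T\big)\qquad(\tau\geq T).
\end{equation}

\smallskip
\textbf{Gluing.} Let $\theta\colon\RR\to[0,1]$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Set
\[
\Omega=\ddb\big(\theta(\tau/T)^4\,\Phi+\Xi\big).
\]
We first take $F=F_0$ and $u=u_{A_1}$. We claim that $\Omega$ is negatively curved on all of $\PP^2\setminus D_0$, provided that $\tau_1$ is fixed large enough and $T$ is then chosen large enough.
\begin{itemize}
\item On the compact set $\{\tau\leq\tau_1\}$, the $C^4$ norm of $\Xi$ is $O(b/T^2)$, while $\ddb\Phi$ is negatively curved.
\item On $\{\tau_1\leq\tau\leq T\}$ we have $0<G'\leq b\tau/T^2$. Lemma~\ref{lines}, \eqref{VW} and \eqref{xi} give
\[
B(\Omega)\geq\big(c\tau^\nu-Cb\tau/T^2\big)W^4+G'(\tau)\big(c-C\tau^{-2}\big)J^4,
\]
and both coefficients are positive.
\item On $\{T\leq\tau\leq2T\}$, Lemma~\ref{lines} and the Cut-off Lemma give
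\[
B\big(\theta(\tau/T)^4\Phi\big)\geq-CT^\nu R^4\geq-CT^\nu\big(V^4+J^4/T\big).
\]
This is absorbed by \eqref{deep}, because $T^\nu\ll b$.
\item On $\{\tau\geq2T\}$, the estimate \eqref{deep} applies directly.
\end{itemize}

Fix such a $T$, and let $Y\subset\PP^2\setminus D_0$ be the compact set on which the depth of $F_0$ is at most $3T$. Now let $S$ be large, and let $F$ be close to $F_0$ and satisfy \eqref{scales}. Then $Y$ misses $D$, its interior contains $\{\tau\leq2T\}$, and $u=u_{A_1}$ near $Y$. In particular $\Omega$ is smooth on $\PP^2\setminus D$. On $Y$ it is as close as we wish to the form just studied, and so it is still negatively curved there. Outside $Y$ we have $\Omega=\ddb\,\Xi$, and \eqref{mix} and \eqref{deep} give
\[
B(\Omega)\geq c(K+V)^4,\qquad\Omega_{11}\leq C(K+V)^2,
\]
where the constants now depend on $T$. The Curvature Criterion applies, with $Q=V+J$ on $Y$ and $Q=V+K$ elsewhere. The Main Theorem is proved.
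\end{proof}

\section{Some discussion}

Holomorphic sectional curvature does not increase on passing to a complex submanifold, and closed submanifolds inherit completeness. Bertini's theorem applies inside the open set given by the Main Theorem, so we obtain the following.

\begin{cor}
Let $M\subset\PP^n$ be a projective manifold of positive dimension. For every $d\geq d_0(n)$ there is a smooth divisor in $|\mathcal O_M(d)|$ whose complement carries a complete K\"ahler metric of holomorphic sectional curvature at most $-1$.
\end{cor}

The affine hypersurface $\{F=1\}\subset\CC^{n+1}$ is an unramified cover of $\PP^n\setminus D$. It is simply connected for $n\geq2$, being the Milnor fibre of an isolated singularity. Part \textbf{(b)} thus gives simply connected affine quintic surfaces in $\CC^3$ with complete K\"ahler metrics of holomorphic sectional curvature at most $-1$.

Our construction yields open sets of hypersurfaces and says nothing about Zariski-generic ones. For $n\geq3$ we have not estimated $d_0(n)$, which grows very quickly along the induction. The following question remains.

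\begin{ques}
For $n\geq3$, what is the least degree of a smooth hypersurface in $\PP^n$ whose complement carries a complete K\"ahler metric of holomorphic sectional curvature at most $-1$?
\end{ques}

For $n=1$ the answer is $3$, and by part \textbf{(b)} it is $5$ for $n=2$.

\begin{thebibliography}{99}

\bibitem{BG} K.~Broder and H.~Gaussier. Curvature of hyperbolic complex manifolds. Preprint arXiv:2606.05452, 2026.

\bibitem{BD} D.~Brotbek and Y.~Deng. Kobayashi hyperbolicity of the complements of general hypersurfaces of high degree. \emph{Geom. Funct. Anal.}, 29:690--750, 2019.

\bibitem{CG} J.~Carlson and P.~Griffiths. A defect relation for equidimensional holomorphic mappings between algebraic varieties. \emph{Ann. of Math.}, 95:557--584, 1972.

\bibitem{Ch} C.-K.~Cheung. Hermitian metrics of negative holomorphic sectional curvature on some hyperbolic manifolds. \emph{Math. Z.}, 201:105--119, 1989.

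\bibitem{Co} M.~Cowen. Families of negatively curved Hermitian manifolds. \emph{Proc. Amer. Math. Soc.}, 39:362--366, 1973.

\bibitem{De} J.-P.~Demailly. Algebraic criteria for Kobayashi hyperbolic projective varieties and jet differentials. In \emph{Algebraic Geometry, Santa Cruz 1995}, Proc. Sympos. Pure Math. 62, Part 2, 285--360, 1997.

\bibitem{Di} S.~Diverio. Existence of global invariant jet differentials on projective hypersurfaces of high degree. \emph{Math. Ann.}, 344:293--315, 2009.

\bibitem{Du} J.~Duval. Around Brody lemma. Preprint arXiv:1703.01850.

\bibitem{G} J.~Globevnik. A complete complex hypersurface in the ball of $\CC^N$. \emph{Ann. of Math.}, 182:1067--1091, 2015.

\bibitem{GR} H.~Grauert and H.~Reckziegel. Hermitesche Metriken und normale Familien holomorpher Abbildungen. \emph{Math. Z.}, 89:108--125, 1965.

\bibitem{GHX} B.~Guo, L.~Hou and S.-Y.~Xie. Kobayashi hyperbolicity conjecture. Preprint arXiv:2612.13488, 2026.

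\bibitem{H} D.~T.~Huynh. Examples of hyperbolic hypersurfaces of low degree in projective spaces. \emph{Int. Math. Res. Not.}, 2016; arXiv:1507.03542.

\bibitem{K} S.~Kobayashi. \emph{Hyperbolic manifolds and holomorphic mappings}. Marcel Dekker, New York, 1970.

\bibitem{M} J.-P.~Mohsen. Construction of negatively curved complete intersections. \emph{Duke Math. J.}, 171, 2022; arXiv:1805.10411.

\bibitem{W} H.~Wu. A remark on holomorphic sectional curvature. \emph{Indiana Univ. Math. J.}, 22:1103--1108, 1973.

\bibitem{Z} M.~Zaidenberg. Stability of hyperbolic imbeddedness and construction of examples. \emph{Math. USSR-Sb.}, 63:351--361, 1989.

\end{thebibliography}
\end{document}
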